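\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\Surj}{\mathrm{Surj}}
\newcommand{\Com}{\mathrm{Com}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\SP}{\mathrm{SP}}
\newcommand{\sk}{\mathrm{sk}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Map}{\mathrm{Map}}
\DeclareMathOperator*{\colim}{colim}

\title{Tree filtrations of spectra\\ and the Whitehead conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

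\begin{document}
\maketitle

\begin{abstract}
Every connected spectrum $E$ is built from extended powers of its infinite loop space, indexed by trees. We study the filtration by the number of leaves. Our main result is that, at a prime $p$, a homotopy class of the $n$-th stage which vanishes in $E$ already vanishes in stage $pn^2$. The bound depends neither on $E$ nor on the degree. We also show that the trees with at most $s$ levels and $p^s$ leaves give a filtration in which every such class vanishes in the very next stage. For $E=\Sigma H\Z$ this implies the Whitehead conjecture on symmetric products, and the second bound is optimal.
\end{abstract}

\section{Introduction}

A connected spectrum $E$ can be reconstructed from its infinite loop space $X=\Omega^\infty E$ in steps. One starts with $\Sigma^\infty X$. Then one attaches cells which identify the formal sum of finitely many points of $X$ with their actual sum, then cells for the relations among these identifications, and so on. The cells are extended powers of $X$ indexed by trees with levels, and each leaf of a tree carries one point of $X$.

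Ba\v{s}i\'c and Nikolaus \cite{BN} use a chain complex of trees to compute the homology of the $K$-theory spectrum $\calK(D)$ of a dendroidal set $D$. They had hoped that trees would also produce new filtrations of $K$-theory spectra, but they observe that their filtration by the number of vertices is just the cell filtration. In this paper we count leaves, and we study homotopy groups. Let $F_nE$ be the part of $E$ built from the trees with at most $n$ leaves. This gives a filtration
\[
\Sigma^\infty X=F_1E\to F_2E\to\cdots\to E .
\]
It is Kuhn's filtration of the topological Andr\'e--Quillen homology of $\Sigma^\infty_+X$ \cite{KuhnMcCord}, in the form given by Behrens and Rezk \cite{BR}.

The maps $\pi_*F_nE\to\pi_*E$ are onto. Each element of the kernel dies in some later stage, but the bound which comes from connectivity grows with the degree. Our main result (Theorem \ref{main} and Corollary \ref{corA}) is a uniform bound: \emph{for every connected $p$-local spectrum $E$ and every $n\geq 1$,}
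\[
\ker\bigl(\pi_*F_nE\to\pi_*E\bigr)=\ker\bigl(\pi_*F_nE\to\pi_*F_{pn^2}E\bigr).
\]
Thus $\pi_*E$ is the image of $\pi_*F_nE$ in $\pi_*F_{pn^2}E$, in all degrees at once. This applies in particular to $\Sigma\calK(D)_{(p)}$ for every dendroidal set $D$.

Counting levels as well gives an exact statement. Let $G_sE$ be the part built from the finitely many trees with at most $s$ levels and at most $p^s$ leaves. We show in Corollary \ref{corB} that there is a natural exact sequence
\[
\cdots\to\pi_{*+2}(G_2E/G_1E)\to\pi_{*+1}(G_1E/G_0E)\to\pi_*\Sigma^\infty X\to\pi_*E\to 0 .
\]

Two special cases have a long history. Exactness at $\pi_*\Sigma^\infty X$ is a form of the generalized Kahn--Priddy theorem of Finkelstein \cite{Fink} and Kuhn \cite{KuhnExt}, which extends \cite{KP}. It holds for all $E$ but concerns only the first stage. On the other hand, G.~W.~Whitehead conjectured exactness at all stages for one spectrum, namely $H\Z$ filtered by the symmetric products $\SP^{p^k}$ of the sphere. This was proved by Kuhn \cite{Kuhn82} and by Kuhn and Priddy \cite{KuhnPriddy}. There are later proofs by Behrens at $p=2$ \cite{Behrens} and by Kuhn \cite{KuhnHecke}, and an analogue for connective $K$-theory was proposed by Arone and Lesh \cite{AL}. These proofs rest on homology calculations which are special to $H\Z$. Our theorem treats all stages for all $E$, and its proof uses no homology calculation. We deduce the Whitehead conjecture in Corollary \ref{whitehead}. This also shows that the growth rate $p^s$ cannot be improved, and that $pn^2$ cannot be replaced by anything less than $pn$ when $n$ is a power of $p$. We do not determine the best bound between $pn$ and $pn^2$.

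The proof has two steps. The first shows that a class in the kernel is killed by cells indexed by \emph{forests}, in which each tree is small but the number of trees is arbitrary. The second cuts these forests coherently into boundedly many pieces. Killing stable classes by their Hurewicz images is the principle behind Kuhn's spacelike resolutions \cite{KuhnSpace}. Reduction to a Sylow subgroup is the idea of Kahn and Priddy, and our contractions are Quillen's conical ones \cite{Quillen}. Fixed points of $p$-groups on partition posets were studied in \cite{AD,ADL}. The new ingredient is a choice of cuts which is compatible with all faces of a forest.

\paragraph{Organization} Section 2 fixes notation, and Section 3 defines the filtration. The two steps of the proof occupy Sections 4 and 5. Section 6 contains the main theorem and its consequences. Section 7 supplies the obstruction argument used in Section 5.

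\section{Preliminaries on modules and partitions}

We work in $\infty$-categories and identify posets with their nerves. A spectrum is \emph{connected} if its homotopy groups vanish in degrees $\leq0$. We fix a prime $p$.

Let $\Surj$ be the category of non-empty finite sets and surjections. A \emph{module} is a presheaf on $\Surj$ with values in spectra or in pointed spaces. In the second case we often suppress $\Sigma^\infty$. A non-unital commutative ring spectrum $R$ defines a covariant functor $K\mapsto R^{\otimes K}$, and for a module $M$ we form the coend
\[
M\circ R=\int^{K\in\Surj}M(K)\otimes R^{\otimes K}.
\]
This preserves colimits in $M$, and $\Surj(-,K)_+\circ R=R^{\otimes K}$. In particular the constant module $S^0$ gives $S^0\circ R=R$. The definition makes sense in any pointed presentably symmetric monoidal $\infty$-category.

Let $\Sym(V)$ be the free non-unital commutative algebra on $V$. The functor $K\mapsto\Sym(V)^{\otimes K}$ is left Kan extended from the functor $K\mapsto V^{\otimes K}$ on bijections. Hence
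\begin{equation}\label{free}
M\circ\Sym(V)\simeq\bigoplus_{k\geq1}\bigl(M(k)\otimes V^{\otimes k}\bigr)_{h\Sigma_k}.
\end{equation}

Let $\Pi(K)$ be the poset of partitions of $K$, where $\lambda\leq\mu$ means that $\mu$ refines $\lambda$. We write $\hat0$ for the partition with one block and $\lambda\vee\mu$ for the coarsest common refinement. A surjection $K\to L$ induces an embedding $\Pi(L)\to\Pi(K)$ which preserves $\vee$ and the number of blocks. Let $\Pi_n(K)$ consist of the partitions with at most $n$ blocks, and put
\[
P(K)=\Pi(K)\setminus\{\hat0\},\qquad P_n(K)=\Pi_n(K)\setminus\{\hat0\}.
\]

\begin{lemma}\label{sylow}
Let a finite $p$-group $S$ act on a finite set $K$ with $|K|\geq2$. Then $S$ fixes an element of $P_p(K)$. If $|K|$ is not a power of $p$, then $S$ fixes an element of $P_2(K)$.
\end{lemma}

\begin{proof}
If the action is not transitive, take one orbit and its complement. Otherwise $|K|$ is a power of $p$, and a point stabilizer lies in a normal subgroup of index $p$. Take the orbits of this subgroup.
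\end{proof}

\section{The tree filtration of a spectrum}

For a connected spectrum $E$ with $X=\Omega^\infty E$, let $I(E)$ be the augmentation ideal of $\Sigma^\infty_+X$. It is a non-unital commutative ring spectrum whose underlying spectrum is $\Sigma^\infty X$.

\begin{definition}
With the convention $A/\emptyset=A_+$, we define modules
\[
t=\Pi/P,\qquad t_n=\Pi_n/P_n,\qquad t^s_n=\sk_s\,t_n ,
\]
and we put
\[
F_nE=t_n\circ I(E),\qquad F^s_nE=t^s_n\circ I(E),\qquad G_sE=F^s_{p^s}E .
\]
\end{definition}

The non-degenerate simplices of $t_n(K)$, apart from the base point, are the strict chains which start at $\hat0$. So $t_n^{n-1}=t_n$, and there is a cofibre sequence
\begin{equation}\label{cone}
(\sk_{s-1}P_n)_+\to S^0\to t^s_n .
\end{equation}
We have $F^0_nE=\Sigma^\infty X$, and
\begin{equation}\label{layers}
F^s_nE/F^{s-1}_nE\simeq\bigoplus_T\Sigma^s\Sigma^\infty(X^{\wedge K_s})_{h\Aut(T)} .
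\end{equation}
Here $T$ runs over the isomorphism classes of chains $\ast=K_0\leftarrow K_1\leftarrow\cdots\leftarrow K_s$ of non-bijective surjections with $|K_s|\leq n$. These are the trees with $s$ levels and at most $n$ leaves. Similarly, for $n\geq2$,
\begin{equation}\label{arity}
F_nE/F_{n-1}E\simeq\Sigma\,\Sigma^\infty(Y_n\wedge X^{\wedge n})_{h\Sigma_n},
\end{equation}
where $Y_n$ is the unreduced suspension of the poset of partitions of $\{1,\dots,n\}$ with more than one and fewer than $n$ blocks.

If $|K|\geq2$, then $P(K)$ has a largest element, so $t(K)$ is contractible. On one-point sets $t$ has the value $S^0$. Hence a map from a module to $t$ is determined by its component at a one-point set. The next lemma, which is due to Kuhn \cite{KuhnMcCord} and Basterra and Mandell \cite{BM}, shows that our filtrations converge to $E$.

\begin{lemma}\label{taq}
There is a natural equivalence $t\circ I(E)\simeq E$ under which $S^0\to t$ induces the counit $\Sigma^\infty X\to E$.
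\end{lemma}

\begin{proof}
The functor $I$ preserves colimits, so $I(\Sigma^mE)$ is the tensor of $I(E)$ with the pointed space $S^m$. By \cite[\S5]{KuhnMcCord} this tensor is $M_m\circ I(E)$, where $M_m(K)=(S^m)^{\wedge K}$. The module $\colim_m\Sigma^{-m}\Sigma^\infty M_m$ is $\Sph$ on one-point sets and zero elsewhere, so it is $t$. Thus
\[
t\circ I(E)\simeq\colim_m\Sigma^{-m}\Sigma^\infty\Omega^\infty\Sigma^mE\simeq E,
\]
and the term $m=0$ gives the counit.
\end{proof}

\section{Killing classes by forests}

In this section no prime is involved. Let $B_n(K)\subset\Pi(K)$ be the simplicial subset of chains $\lambda_0\leq\cdots\leq\lambda_i$ such that each block of $\lambda_0$ contains at most $n$ blocks of $\lambda_i$. Let $B_n'=B_n\cap P$. We have $\Pi_n\subset B_n$, and a chain in $B_n$ which starts at $\hat0$ lies in $\Pi_n$. Therefore $B_n/B'_n=t_n$. We write
\[
a\colon(B_n)_+\to t_n,\qquad b\colon(B_n)_+\to S^0
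\]
for the quotient map and the collapse map. A subscript $\bullet$ means that we regard a simplicial set as a simplicial object in discrete spaces.

\begin{lemma}\label{snaith}
Let $E$ be connected, and let $Z_\bullet=(t_n)_\bullet\circ I(E)$, with its augmentation to $E$. There is an equivalence of simplicial spectra
\[
\Sigma^\infty\Omega^\infty Z_\bullet\simeq(B_n)_{\bullet+}\circ I(E)
\]
under which $a$ induces the counit to $Z_\bullet$ and $b$ induces $\Sigma^\infty\Omega^\infty$ of the augmentation.
\end{lemma}

\begin{proof}
Let $\calO$ be the operad with colours $1,\dots,n$ which has one operation $(w_1,\dots,w_k)\to w$ if $k\geq 0$ and $\sum w_i\leq w$, and no others. Let $\calO_0$ be the suboperad of operations of arity at most one, and let $q\colon\calO\to\Com$ be the unique map. Let $C$ be the free--forgetful comonad on $\calO$-algebras relative to $\calO_0$-algebras. For a commutative algebra $A$ in a presentably symmetric monoidal $\infty$-category, put
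\[
L_\bullet A=q_!\,C^{\bullet+1}q^*A .
\]
This is a simplicial commutative algebra augmented to $A$. It is built from restrictions and operadic left Kan extensions \cite[\S3.1.3]{HA}, so it commutes with colimit preserving symmetric monoidal functors. Deleting the nullary operations from all three operads gives a construction $L^{nu}_\bullet$ for non-unital algebras.

\emph{Step 1: spaces.} The free $\calO$-algebra on an $\calO_0$-algebra of connected spaces is connected in each colour. Indeed, it is a colimit of products of connected spaces over a category with an initial object. The algebra $L_iX$ is the free commutative monoid on the pointed space $(C^iq^*X)(n)$, so it is connected too. Hence $L_\bullet X=\Omega^\infty Z'_\bullet$ for a simplicial connected spectrum $Z'_\bullet$ augmented to $E$.

\emph{Step 2: spectra.} For each of the three operads, adjoining a unit is a left Kan extension, and so it commutes with the free functors. It is given in each colour by $V\mapsto\Sph\oplus V$, and so it also commutes with the restrictions. Since $\Sigma^\infty_+X=\Sph\oplus I(E)$, we get
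\[
\Sigma^\infty_+L_\bullet X\simeq L_\bullet\Sigma^\infty_+X\simeq\Sph\oplus L^{nu}_\bullet I(E).
\]
Thus $I(Z'_\bullet)\simeq L_\bullet^{nu}I(E)$ as simplicial algebras over $I(E)$.

\emph{Step 3: the universal example.} Consider presheaves of spaces on all finite sets and surjections, with Day convolution for disjoint union. The presheaf $R_0$ represented by a point is the universal non-unital commutative algebra. The functor classifying $I(E)$ sends a presheaf $M$ supported on non-empty sets to $M_+\circ I(E)$. So it suffices to compute $L^{nu}_\bullet R_0$.

In the non-unital setting, $(C^iq^*R_0)(w)$ is the summand of the $i$-fold iterate $\Sym\cdots\Sym(R_0)$ which involves at most $w$ copies of $R_0$. The algebra $L^{nu}_iR_0$ is $\Sym$ of this summand for $w=n$. Its value at $K$ is therefore the groupoid of chains of surjections
\[
K\to K_i\to\cdots\to K_0
\]
such that the fibres of $K_i\to K_0$ have at most $n$ elements. This groupoid is discrete. The faces omit a set $K_j$ and the degeneracies repeat one. Hence $L^{nu}_\bullet R_0=(B_n)_\bullet$, and the augmentation is $b$. Since everything is discrete, there are no further coherences to check.

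\emph{Step 4: indecomposables.} By Lemma \ref{taq}, $Z'_\bullet\simeq t\circ I(Z'_\bullet)$, and the counit is induced by $S^0\to t$. This can again be computed in the universal example, after adding base points. By \eqref{free} the map $\Sym(V)\to t\circ\Sym(V)\simeq V$ is the projection. In our case it collapses the chains with $|K_0|\geq2$, so it is the map $a$ of discrete simplicial objects. Thus $Z'_\bullet\simeq Z_\bullet$. The augmentation of $Z'_\bullet$ comes from a map $t_n\to t$ which is the identity at one-point sets. This map is the inclusion.
\end{proof}

Define the module $U^s_n$ by the cofibre sequence
\[
(\sk_sB'_n)_+\to S^0\xrightarrow{\ e\ }U^s_n .
\]
By \eqref{cone}, the inclusion $\sk_{s-1}P_n\subset\sk_sB'_n$ induces a map $j\colon t^s_n\to U^s_n$.

\begin{proposition}\label{kill}
Let $W$ be a pointed space, and let $f\colon\Sigma^s\Sigma^\infty W\to F^s_nE$ be a map which becomes null in $E$. Then $j\circ f\colon \Sigma^s\Sigma^\infty W\to U^s_n\circ I(E)$ is null.
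\end{proposition}

\begin{proof}
By the Dold--Kan correspondence \cite[Theorem 1.2.4.1]{HA}, passing to skeleta identifies simplicial spectra with sequences of spectra. The $s$-skeleton of $Z_\bullet$ is $F^s_nE$. Let $S^s_\bullet=\Delta^s/\partial\Delta^s$. The skeleta of $\Sigma^\infty(S^s_\bullet\wedge W)$ vanish below degree $s$ and equal $\Sigma^s\Sigma^\infty W$ from then on. So $f$ comes from a simplicial map $\Sigma^\infty(S^s_\bullet\wedge W)\to Z_\bullet$. Let
\[
g\colon S^s_\bullet\wedge W\to\Omega^\infty Z_\bullet
\]
be its adjoint. By Lemma \ref{snaith}, the $s$-skeleton of $\Sigma^\infty g$ is a map
\[
h\colon\Sigma^s\Sigma^\infty W\to(\sk_sB_n)_+\circ I(E)
\]
with $ah\simeq f$. Moreover $bh$ is $\Sigma^\infty$ of the map $\Sigma^sW\to X$ adjoint to the image of $f$ in $E$. Hence $bh$ is null.

The map $b\colon(\sk_sB_n)_+\to S^0$ lies under $(\sk_sB_n')_+$, so it induces a map of cofibres $t^s_n\to U^s_n$. This map is $j$. To see this, include the pair $(\hat0\ast\sk_{s-1}P_n,\ \sk_{s-1}P_n)$ into $(\sk_sB_n,\sk_sB_n')$, which is an isomorphism on quotients. We conclude that $ja\simeq eb$, and so $jf\simeq jah\simeq ebh\simeq0$.
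\end{proof}

\section{Cutting forests}

In this section all spectra are localized at $p$.

\begin{definition}
A \emph{forest} of dimension $i$ is a chain $c=(K_0\leftarrow\cdots\leftarrow K_i)$ of non-bijective surjections of finite sets with $|K_0|\geq2$. Its set of \emph{leaves} is $\ell(c)=K_i$. A \emph{face} $c'\to c$ is an isomorphism of $c'$ with a subchain of $c$. It is \emph{proper} if it is not an isomorphism. A \emph{family} is a full subcategory of the category of forests and faces which has bounded dimension and contains all faces of its objects.
\end{definition}

A face $c'\to c$ gives a surjection $\ell(c)\to\ell(c')$. So a presheaf $Q$ on $\Surj$ defines a covariant functor $c\mapsto Q(\ell(c))$.

For a family $\calD$ let $N_\calD(K)\subset P(K)$ be the subcomplex of those strict chains of partitions whose sets of blocks form a forest in $\calD$. The category of pairs $(c,\,K\twoheadrightarrow\ell(c))$ with $c\in\calD$ is equivalent to the poset of non-degenerate simplices of $N_\calD(K)$. Barycentric subdivision therefore gives $N_\calD\simeq\colim_{c\in\calD^{op}}\Surj(-,\ell(c))$, and hence
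\begin{equation}\label{maps}
\Map(\Sigma^\infty_+N_\calD,M)\simeq\lim_{c\in\calD}M(\ell(c))
\end{equation}
for every module $M$.

A \emph{section} of a functor $\Gamma$ from $\calD$ to simplicial sets is a natural transformation $\Sph\to\Sigma^\infty_+\Gamma$ over the constant functor $\Sph$. By \eqref{maps}, sections of $c\mapsto Q(\ell(c))$ are the same as maps $\Sigma^\infty_+N_\calD\to\Sigma^\infty_+Q$ over $\Sph$. The identity of $N_\calD$ corresponds to the unique section of the contractible subfunctor which sends $c$ to the closed simplex spanned by $c$.

\begin{proposition}\label{cut}
Let $N\geq n$ and $N\geq\min\{p^{s+1},(s+1)pn\}$. Then the inclusion $t^s_n\to t^{s+1}_N$ factors, stably and $p$-locally, through $j\colon t^s_n\to U^s_n$.
\end{proposition}

\begin{proof}
Let $\calD$ be the family of forests of dimension $i\leq s$ for which the fibres of $K_i\to K_0$ have at most $n$ elements. Then $N_\calD=\sk_sB'_n$. We will find subposets $Q(c)\subset P_N(\ell(c))$, functorial in $c\in\calD$, with the following property.
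\begin{itemize}
\item[$(*)$] A Sylow $p$-subgroup $S$ of $\Aut(c)$ fixes an element $\kappa\in Q(c)$ such that $\lambda\vee\kappa\in Q(c)$ whenever $\lambda$ comes from $Q(c')$ for a proper face $c'\to c$.
\end{itemize}

\emph{Step 1: the case $N\geq p^{s+1}$.} For $c$ of dimension $i$ put $Q(c)=P_{p^{i+1}}(\ell(c))$. Lemma \ref{sylow} gives an $S$-fixed $\kappa\in P_p(\ell(c))$. A partition coming from a proper face has at most $p^i$ blocks, so $(*)$ holds.

\emph{Step 2: the case $N\geq(s+1)pn$.} Call $c$ \emph{homogeneous} if $\Aut(c)$ acts transitively on $\ell(c)$. All forests of dimension $0$ are homogeneous, and so are all faces of a homogeneous forest. In a homogeneous forest $|K_{r-1}|$ divides $|K_r|$ for every $r$.

Put $w(K)=p$ if $|K|$ is a power of $p$, and $w(K)=2$ otherwise. For homogeneous $c$ let $w(c)=\prod_{r=0}^iw(K_r)$. For $r\geq1$ we have $w(K_r)\leq|K_r|/|K_{r-1}|$, since this ratio is an integer greater than $1$, and it is a power of $p$ if $|K_r|$ is. Hence, for homogeneous $c\in\calD$,
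\[
w(c)\leq p\,|K_i|/|K_0|\leq pn .
\]
For arbitrary $c\in\calD$ let $m(c)\leq pn$ be the maximum of $w$ over the homogeneous faces of $c$, including $c$ itself if it is homogeneous.

If $c$ has dimension $i$, let $Q(c)$ consist of the partitions in $P(\ell(c))$ of the form $\mu\vee\nu$, where
\begin{itemize}
\item $\mu$ has at most $m(c)$ blocks, and
\item $\nu$ has at most $i+1$ blocks, each of which is a union of $\Aut(c)$-orbits.
\end{itemize}
These partitions have at most $(s+1)pn\leq N$ blocks. For a face $c'\to c$ we have $m(c')\leq m(c)$, and $\Aut(c)$ acts on $\ell(c')$ through $\Aut(c')$. So $Q$ is a functor. We now check $(*)$.

Suppose that $c$ is not homogeneous, so that $i\geq1$. Let $\kappa\in Q(c)$ consist of one $\Aut(c)$-orbit $O$ and its complement. A partition coming from a proper face has the form $\mu\vee\nu$, where $\mu$ has at most $m(c)$ blocks and $\nu$ has at most $i$ blocks, all of them $\Aut(c)$-invariant. The orbit $O$ lies in a single block of $\nu$. Thus $\nu\vee\kappa$ has at most $i+1$ blocks, all invariant, and $\mu\vee\nu\vee\kappa\in Q(c)$.

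Suppose that $c$ is homogeneous. Then $\nu=\hat0$ is forced for $c$ and all its faces. So $Q(c')=P_{w(c')}(\ell(c'))$ for every face $c'$, including $c$. If $|K_i|$ is a power of $p$, then so are all $|K_r|$, and $w(c')\leq w(c)/p$ for proper faces. In this case take an $S$-fixed $\kappa\in P_p(\ell(c))$. Otherwise Lemma \ref{sylow} gives an $S$-fixed $\kappa\in P_2(\ell(c))$, and $w(c')\leq w(c)/2$ for proper faces. In both cases $(*)$ holds.

\emph{Step 3: construction of the factorization.} For $c$ of dimension $i$ put $\Gamma(c)=\sk_iQ(c)$. Let $Q^\partial(c)\subset Q(c)$ be the full subposet of partitions coming from proper faces. All proper faces map into $\sk_{i-1}Q^\partial(c)\subset\Gamma(c)$. By $(*)$, the inequalities
\[
\lambda\leq\lambda\vee\kappa\geq\kappa
\]
give $S$-equivariant simplicial homotopies from the inclusion of $Q^\partial(c)$ into $Q(c)$ to the constant map at $\kappa$. They carry the $(i-1)$-skeleton into the $i$-skeleton. By Proposition \ref{carrier}(a), $\Gamma$ has a section. It defines a map
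\[
\sigma\colon\Sigma^\infty_+\sk_sB'_n\to\Sigma^\infty_+\sk_sP_N
\]
over $\Sph$. Taking cofibres of the maps to $\Sph$, we obtain $\bar\sigma\colon U^s_n\to t^{s+1}_N$.

\emph{Step 4: the composite $\bar\sigma j$.} It remains to show that the restriction of $\sigma$ to $\sk_{s-1}P_n$ is homotopic over $\Sph$ to the inclusion. We have $\sk_{s-1}P_n=N_{\calD_0}$, where $\calD_0$ consists of the forests of dimension at most $s-1$ with at most $n$ leaves. For $c\in\calD_0$ of dimension $i$ put
\[
\Gamma_0(c)=\sk_iP(\ell(c)),\qquad\Gamma_1(c)=\sk_{i+1}P(\ell(c)).
\]
Since $n\leq N$, we have $\Gamma_1(c)\subset\sk_sP_N(\ell(c))$. Both $\sigma$ and the inclusion come from sections of $\Gamma_0$. Every proper face $c'\to c$ maps $\Gamma_1(c')$ into $\Gamma_0(c)$. The poset $P(\ell(c))$ has a largest element, so $\Gamma_0(c)\to\Gamma_1(c)$ is $\Aut(c)$-equivariantly homotopic to a constant map. By Proposition \ref{carrier}(b), the two sections become homotopic in $\Gamma_1$.
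\end{proof}

\section{The filtration and its homotopy groups}

Throughout this section $E$ is a connected $p$-local spectrum.

\begin{thm}\label{main}
Let $n\geq1$ and $s\geq0$, and let $N\geq n$ satisfy
\[
N\geq\min\{p^{s+1},\,(s+1)pn\}.
\]
For every pointed space $W$, a map $\Sigma^s\Sigma^\infty W\to F^s_nE$ which becomes null in $E$ becomes null in $F^{s+1}_NE$. Moreover, in all degrees,
\[
\ker\bigl(\pi_*F^s_nE\to\pi_*E\bigr)=\ker\bigl(\pi_*F^s_nE\to\pi_*F^{s+1}_NE\bigr).
\]
\end{thm}

\begin{proof}
The spectrum $I(E)$ is $p$-local, so $M\circ I(E)$ depends only on the $p$-localization of $M$. By Proposition \ref{cut}, the map $F^s_nE\to F^{s+1}_NE$ factors through $U^s_n\circ I(E)$ by way of $j$. The first claim now follows from Proposition \ref{kill}.

Let $x\in\pi_dF^s_nE$ vanish in $E$. We may assume $d\geq 1$, since $F^s_nE$ is connected. If $d\geq s$, apply the first claim with $W=S^{d-s}$. If $d<s$, then $x$ lifts to $F^d_nE$, because $F^i_nE/F^{i-1}_nE$ is $i$-connected by \eqref{layers}. We then apply the first claim with $d$ in place of $s$ and $W=S^0$.
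\end{proof}

\begin{corollary}\label{corA}
Every class in $\pi_*F_nE$ which vanishes in $E$ vanishes in $F_{pn^2}E$. The same holds for maps $\Sigma^{n-1}\Sigma^\infty W\to F_nE$. In particular, the map $E/F_nE\to E/F_{pn^2}E$ is zero on homotopy groups.
\end{corollary}

\begin{proof}
Take $s=n-1$ in Theorem \ref{main}. For the last statement, $\pi_*F_nE\to\pi_*E$ is onto, because $\pi_*\Sigma^\infty X\to\pi_*E$ is. So $\pi_{*+1}(E/F_nE)$ is its kernel.
\end{proof}

Thus, in the homotopy spectral sequence of $F_*E$, every permanent cycle in a column $n\geq2$ is killed by differentials starting in columns at most $pn^2$.

\begin{corollary}\label{corB}
Every class in $\pi_*G_sE$ which vanishes in $E$ vanishes in $G_{s+1}E$. The same holds for maps $\Sigma^s\Sigma^\infty W\to G_sE$. The boundary maps form an exact sequence
\[
\cdots\to\pi_{*+2}(G_2E/G_1E)\to\pi_{*+1}(G_1E/G_0E)\to\pi_*\Sigma^\infty X\to\pi_*E\to0 .
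\]
\end{corollary}

\begin{proof}
Take $n=p^s$ and $N=p^{s+1}$ in Theorem \ref{main}. Let $A^s_*$ be the kernel of $\pi_*G_sE\to\pi_*E$. For $s\geq1$, the image of $\pi_*G_{s-1}E$ in $\pi_*G_sE$ maps isomorphically to $\pi_*E$. This gives short exact sequences
\[
0\to A^s_*\to\pi_*(G_sE/G_{s-1}E)\to A^{s-1}_{*-1}\to0,
\]
which we splice together.
\end{proof}

\begin{example}
Let $R$ be a ring and let $E$ be the connected cover of $K(R)_{(p)}$. Then $\Sigma^\infty X\simeq\Sigma^\infty BGL(R)_{(p)}$. By \eqref{layers}, each $G_sE$ is built from finitely many extended powers of $BGL(R)$, of degree at most $p^s$. So Corollary \ref{corB} resolves all higher $p$-local $K$-groups of $R$ at once, by spectra whose cells do not involve the plus construction.
\end{example}

We finally turn to $H=\Sigma H\Z_{(p)}$. Let $\SP^n$ be the $n$-th symmetric product of the sphere spectrum, localized at $p$, and put $S_k=\Sigma\SP^{p^k}$. We use three facts.
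\begin{enumerate}
\item[(i)] The spectra $\SP^n$ are of finite type, and $H^*(H;\F_p)\to H^*(\Sigma\SP^n;\F_p)$ is onto. The quotient $\SP^n/\SP^{n-1}$ is non-zero exactly when $n$ is a power of $p$ \cite{Nakaoka}.
\item[(ii)] For $k\geq 1$ we have $\SP^{p^k}/\SP^{p^{k-1}}\simeq\Sigma^kL(k)$, where $L(k)$ is a retract of the $p$-localization of $\Sigma^\infty_+B(\Z/p)^k$ \cite{MP}.
\item[(iii)] For $n\geq2$ the quotient $\SP^n/\SP^{n-1}$ is the $p$-localization of $\Sigma^\infty(Y_n\wedge S^n)_{h\Sigma_n}$ \cite{AD}.
\end{enumerate}

\begin{corollary}[{\cite{Kuhn82,KuhnPriddy}}]\label{whitehead}
The map $\pi_d\SP^{p^k}\to\pi_d\SP^{p^{k+1}}$ is zero for all $d>0$.
\end{corollary}

\begin{proof}
We construct compatible maps $u_k\colon S_k\to G_kH$, starting from $S_0=\Sigma\Sph_{(p)}=G_0H$. Suppose that $u_{k-1}$ is given. A map $S_{k-1}\to H$ is determined by its restriction to the bottom cell, so the composite $S_{k-1}\to G_{k-1}H\to H$ is the standard map. Hence the attaching map $\Sigma^kL(k)\to S_{k-1}$ of $S_k$, followed by $u_{k-1}$, becomes null in $H$. By (ii) and Corollary \ref{corB} it becomes null in $G_kH$. This gives $u_k$.

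The composite $v_k\colon S_k\to G_kH\to F_{p^k}H$ lies over $H$. By (i) it is onto in mod $p$ cohomology. By \eqref{arity} and (iii), the filtrations $F_nH$ and $\Sigma\SP^n$ have equivalent layers. By (i), the cohomology of $S_k$ is the sum of the cohomologies of its layers. So in each degree the cohomology of $F_{p^k}H$ has at most the dimension of that of $S_k$. It follows that $v_k$ is an equivalence, and so $u_k$ has a retraction.

A class in $\pi_dS_k$ with $d>1$ vanishes in $H$. By Corollary \ref{corB} its image vanishes in $G_{k+1}H$. Since $u_{k+1}$ has a retraction, the class vanishes in $S_{k+1}$.
\end{proof}

\begin{corollary}
For every $s\geq0$ there is a class in $\pi_*G_sH$ which vanishes in $H$ but is non-zero in $F_NH$ for all $N$ with $p^s\leq N<p^{s+1}$.
\end{corollary}

\begin{proof}
By (i) the map $S_s\to H$ is not an equivalence, although it is an isomorphism on $\pi_1$. So there is a non-zero $x\in\pi_dS_s$ with $d>1$. For $N$ in the given range, (i) and (iii) show that $F_NH\simeq F_{p^s}H\simeq S_s$. Take $u_s(x)$.
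\end{proof}

\section{Carrier argument}

It remains to prove the statement about sections which was used in Section 5. Spectra are again $p$-local, and $\calD$ is a family of forests. For a functor $A$ on $\calD$ let $\partial A(c)$ be the colimit of $A(c')$ over the proper faces $c'\to c$. It carries an action of $\Aut(c)$.

\begin{lemma}\label{null}
Let $\varphi\colon A\to A'$ be a natural transformation of functors from $\calD$ to $p$-local spectra. Suppose that, for every $c$, the map
\[
\partial A'(c)\sqcup_{\partial A(c)}A(c)\to A'(c)
\]
is null as a map of spectra with an action of a Sylow $p$-subgroup of $\Aut(c)$. Then $\varphi$ is null.
\end{lemma}

\begin{proof}
First let $G$ be a finite group with Sylow $p$-subgroup $S$. The composite $\Sph\to\Sigma^\infty_+G/S\to\Sph$ of the transfer and the projection is an equivalence of $p$-local spectra with $G$-action. Hence a $G$-map which is null as an $S$-map is null. So the displayed maps are $\Aut(c)$-equivariantly null.

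We use induction on the maximal dimension $i$ of a forest in $\calD$. Let $A_{<}$ be the left Kan extension to $\calD$ of the restriction of $A$ to forests of dimension less than $i$, and define $A'_<$ likewise. Then $A_<(c)=\partial A(c)$ in dimension $i$. By induction $A_<\to A'_<$ is null. A null-homotopy gives a factorization of $\varphi$ as
\[
A\to A/A_<\to A'_<\sqcup_{A_<}A\to A' .
\]
The functor $A/A_<$ is supported on the forests of dimension $i$, and all morphisms out of these are isomorphisms. So a map out of $A/A_<$ is a collection of $\Aut(c)$-maps, one for each isomorphism class of such forests $c$. For the map $A/A_<\to A'$ each of these is null by the first paragraph.
\end{proof}

\begin{proposition}\label{carrier}
Let $\Gamma$, $\Gamma_0$ and $\Gamma_1$ be functors from $\calD$ to simplicial sets.
\begin{enumerate}
\item[(a)] Suppose that for every $c$ the map $\partial\Gamma(c)\to\Gamma(c)$ factors through a point up to homotopy, equivariantly for a Sylow $p$-subgroup of $\Aut(c)$. Then $\Gamma$ has a section.
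\item[(b)] Suppose that $\Gamma_0\subset\Gamma_1$, that every proper face $c'\to c$ maps $\Gamma_1(c')$ into $\Gamma_0(c)$, and that $\Gamma_0(c)\to\Gamma_1(c)$ factors through a point up to $\Aut(c)$-equivariant homotopy. Then any two sections of $\Gamma_0$ become homotopic as sections of $\Gamma_1$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Let $A=\Sph$, and let $A'$ be the cofibre of $\Sigma^\infty_+\Gamma\to\Sph$. The pushout in Lemma \ref{null} is the cofibre of $\Sigma^\infty_+\partial\Gamma(c)\to\Sph$. Its map to $A'(c)$ factors, equivariantly for the Sylow subgroup, through the cofibre of $\Sigma^\infty_+\ast\to\Sph$, which is zero. So $\Sph\to A'$ is null. A null-homotopy of this map is a section of $\Gamma$.

(b) Let $A$ and $A'$ be the fibres of $\Sigma^\infty_+\Gamma_0\to\Sph$ and $\Sigma^\infty_+\Gamma_1\to\Sph$. By the hypothesis on proper faces, the map in Lemma \ref{null} factors through $A(c)\to A'(c)$, which is equivariantly null. So $A\to A'$ is null. Two sections of $\Gamma_0$ differ by a map $\Sph\to A$, and the claim follows.
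\end{proof}

\end{document}
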